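\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\rn}{\rr^N}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\Gm}{\Gamma}
\newcommand{\dl}{\delta}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\pl}{\partial}
\newcommand{\ple}{\partial E}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\wo}{W^{1,p}_o}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\essup}{\operatornamewithlimits{ess\,sup}}
\newcommand{\essinf}{\operatornamewithlimits{ess\,inf}}
\newenvironment{proof}{\medskip\noindent{\bf Proof:} }%
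{\hfill\rule{.6em}{.6em}\medskip}

\title{The Wiener Criterion for Quasi-Minima\\ of Variational Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The boundary points at which all Q-minima attain their continuous data
are characterized by the divergence of a Wiener integral
[(\ref{Eq:I}) and Theorem~\ref{Thm:main}]. The integral depends
explicitly on the product of $Q$ and the ellipticity ratio, and the
criterion is the classical one only if this product is one.
\end{abstract}

\section{Introduction}\label{S:intro}
Throughout, $N\ge2$, $1<p\le N$, and $E\subset\rn$ is open and bounded.
Fix constants $Q\ge1$ and $0<C_o\le C_1$. To a Carath\'eodory integrand
$f:E\times\rr\times\rn\to\rr$ such that
\begin{equation}\label{Eq:f}
C_o|\xi|^p\le f(x,s,\xi)\le C_1|\xi|^p,
\end{equation}
associate the functional
\[
J(u;A)=\int_A f(x,u,Du)\,dx,\qquad A\subset E\ \text{ measurable}.
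\]
We call $u\in W^{1,p}(E)$ a Q-minimum for $J$ in $E$ if
\begin{equation}\label{Eq:Qmin}
J\big(u;[\vp\ne0]\big)\le Q\,J\big(u+\vp;[\vp\ne0]\big)
\end{equation}
for every $\vp\in\wo(E)$. If this is required only for $\vp\ge0$
(for $\vp\le0$), then $u$ is a Q-superminimum (a Q-subminimum).
Q-minima are continuous in $E$ (\cite{GG}). The boundary datum of $u$ is
$g\in W^{1,p}(\rn)\cap C(\rn)$ if
\begin{equation}\label{Eq:data}
u-g\in\wo(E).
\end{equation}
A point $y\in\ple$ is \emph{regular} if $u(x)\to g(y)$ as $E\ni x\to y$,
for every $f$ as in (\ref{Eq:f}), every such $g$, and every Q-minimum $u$
with datum $g$. Define $K\ge1$ and $\al\ge1$ by
\begin{equation}\label{Eq:alpha}
K=Q\,\frac{C_1}{C_o}=\frac{\al^p}{1+p(\al-1)}.
\end{equation}
The last expression increases strictly from $1$ to $\infty$ for
$\al\in[1,\infty)$, so $\al$ is well defined. If $p=2$, then
$\al=K+\sqrt{K^2-K}$.

For a compact subset $F$ of a ball $B$, let $c_p(F,B)$ be the infimum of
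$\int_B|D\vp|^pdx$ over all $\vp\in C_o^\infty(B)$ with $\vp\ge1$ on $F$.
Let $\sigma_N$ be the area of the unit sphere, and for $0<t<2$ set
\begin{equation}\label{Eq:theta}
\Gm(t)=\int_t^2s^{-\frac{N-1}{p-1}}ds,\qquad
\theta_y(t)=\Gm(t)\bigg[\frac{c_p\big(E^c\cap\bar B_t(y),B_2(y)\big)}
{\sigma_N}\bigg]^{\frac1{p-1}}.
\end{equation}
Then $\theta_y^{p-1}(t)\in[0,1]$ is the ratio of the capacities of
$E^c\cap\bar B_t(y)$ and $\bar B_t(y)$ in $B_2(y)$. For $0\le\rho<R\le1$
introduce the Wiener integral
\begin{equation}\label{Eq:I}
I_\al(y;\rho,R)=\int_\rho^R[\theta_y(t)]^\al\,\frac{|\Gm'(t)|}{\Gm(t)}\,dt .
\end{equation}
In terms of the relative capacity
$\dl_y(t)=t^{p-N}c_p(E^c\cap\bar B_t(y),B_2(y))$, it is comparable, with
constants depending only on $N$, $p$, $\al$, to
\[
\int_\rho^R[\dl_y(t)]^{\frac{\al}{p-1}}\frac{dt}t\quad\text{if }p<N,\qquad
\int_\rho^R[\dl_y(t)]^{\frac{\al}{N-1}}\Big(\ln\frac2t\Big)^{\al-1}
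\frac{dt}t\quad\text{if }p=N.
\]
We prove the following.

\begin{theorem}\label{Thm:main}
Let $1<p\le N$, and let $\al$ be given by (\ref{Eq:alpha}). A point
$y\in\ple$ is regular if and only if $I_\al(y;0,1)=\infty$. More
precisely:
\begin{itemize}
\item[(i)] There is $\gm>1$, depending only on $N$, $p$, $K$, such that
for every Q-minimum $u$ with datum $g$, and all $0<\rho<R\le1$,
\begin{equation}\label{Eq:est}
\begin{aligned}
\sup_{E\cap B_\rho(y)}|u-g(y)|&\le\max_{\ple\cap\bar B_R(y)}|g-g(y)|\\
&\quad+\gm\exp\Big(-\frac1\gm I_\al(y;\rho,R)\Big)
\sup_{E\cap B_R(y)}|u-g(y)|.
\end{aligned}
\end{equation}
\item[(ii)] If $I_\al(y;0,1)<\infty$, there are an integrand $f$
satisfying (\ref{Eq:f}) and convex in $\xi$, a Lipschitz datum $g$, and a
Q-minimum $u$ for $J$ with datum $g$, such that
\[
\liminf_{E\ni x\to y}u(x)<g(y).
\]
\end{itemize}
\end{theorem}

If $C_o=C_1$, the integrand is necessarily $C_o|\xi|^p$, and the theorem
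characterizes the regular points for the Q-minima of the $p$-energy
$\int|Du|^pdx$. If $Q=1$, it concerns absolute minimizers. Regularity
depends on $Q$, $C_o$, $C_1$ only through $K$, and we speak of
$K$-regular points. The $1$-regular points are those that are regular for
the $p$-Laplacian.

\begin{corollary}\label{Cor:K}
For every $1<p\le N$ and $K\ge1$ there is a domain with a boundary point
that is $K$-regular, and is not $K'$-regular for any $K'>K$. For $N=3$,
$p=2$, $K=1$, one can take the origin and
\[
E=B_1(0)\setminus\big\{x_3\ge0,\ x_1^2+x_2^2\le x_3^4\big\}.
\]
\end{corollary}

\begin{corollary}\label{Cor:Kellogg}
For every $1<p\le N$ there are a domain $E$ and a compact set
$F\subset\ple$ of positive $p$-capacity, such that no point of $F$ is
$K$-regular for any $K>1$.
\end{corollary}

\subsection{Novelty and Significance}\label{S:comments}
For $\al=1$ the criterion is classical. It goes back to Wiener
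(\cite{wiener}) for the Laplacian. For the $p$-Laplacian, sufficiency is
due to Maz'ya (\cite{maz}), and necessity in the whole range of $p$ to
Kilpel\"ainen and Mal\'y (\cite{KM}). For quasi-linear equations in
divergence form the exponent remains $1/(p-1)$, whatever the ellipticity
ratio (\cite{GZ,KM}).

For Q-minima, Ziemer (\cite{ziem}) gave a sufficient condition with an
exponentially small function of $\dl_y(t)$ in the integral. DiBenedetto
and Gianazza (\cite{DG}) replaced it by a power $[\dl_y(t)]^{1/\epsilon}$,
for some small $\epsilon$, and left open whether $\epsilon=p-1$ is
admissible. The strongest earlier result we know of is by J.~Bj\"orn
(\cite{JB16}). Building on capacitary estimates of Martio (\cite{martio}),
she proved that any exponent strictly larger than $\al/(p-1)$ gives a
sufficient condition, with capacities taken relative to $B_{2t}(y)$. She
also showed, by means of radial powers, that the exponent in the
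underlying potential estimates cannot be less than $\al/(p-1)$. The known
necessary conditions (\cite{KM,JB09}) do not depend on $Q$, and the gap
between the two kinds of conditions is pointed out in \cite{JB16}.

Theorem~\ref{Thm:main} closes this gap. Part (i) reaches the endpoint
exponent, and for $p=N$ identifies the correct logarithmic weight.
Part (ii) shows that the resulting condition is necessary, for every open
set and with no loss in $Q$. Hence, for $p<N$, the largest admissible
value of the parameter in \cite{DG} is
\[
\epsilon=\frac{p-1}{\al},
\]
and $\epsilon=p-1$ fails as soon as $K>1$. In particular, absolute
minimizers of integrals satisfying (\ref{Eq:f}) can be discontinuous at
points which are regular for all the corresponding divergence form
equations. Corollary~\ref{Cor:Kellogg} shows that the Kellogg property
fails for Q-minima. A.~Bj\"orn (\cite{AB}) proved that each single
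Q-minimum attains its data outside a set of capacity zero; that set cannot
be chosen independently of the Q-minimum.

The relation (\ref{Eq:alpha}) expresses that $K$ is the best
quasiminimizing constant of $t^\al$ on $(0,1)$, as found by Judin and
Martio for $p=2$ and by A.~and J.~Bj\"orn in general (see \cite{BB,JB16}).
Our proof of (ii) starts from this example, and takes $\al$-th powers of
$p$-superharmonic functions, one for each scale. The difficulty is to join
them, since the minimum of two $K$-superminima is in general not a
$K$-superminimum (\cite{BBK}). The new tool is a differential inequality
(\S\ref{S:diff}) which is stable under taking minima, and which implies
quasi-superminimality with the exact constant. The proof of (i) follows
the scheme of \cite{martio,JB16}, with a new estimate for the energy of
sublevel sets (\S\ref{S:level}).

\begin{remark}{\normalfont
Often (\ref{Eq:Qmin}) is required only for compactly supported $\vp$, with
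the integrals extended over the support of $\vp$. This condition follows
from ours, and for the $p$-energy the two are equivalent, with the same
constant (\cite[Proposition~3.2]{AB}). Since (i) only uses
quasiminimality for the $p$-energy, Theorem~\ref{Thm:main} holds with
either definition.}
\end{remark}

\section{Main Tools in the Proof of Theorem~\ref{Thm:main}}\label{S:tools}
We take $y=0$ and write $B_t=B_t(0)$ and $\theta=\theta_0$. The letter
$\gm$ denotes positive constants depending only on $N$, $p$, $K$. The
terms $K$-minimum, $K$-subminimum and $K$-superminimum refer to the
$p$-energy. By (\ref{Eq:f}), a Q-minimum for $J$ is a $K$-minimum.

We use freely the basic theory of Sobolev functions, capacities and
$p$-superharmonic functions in \cite{HKM}. Sobolev functions are taken
quasicontinuous, and ``q.e.'' means outside a set of $p$-capacity zero.
Recall that a function in $W^{1,p}(\rn)$ belongs to $\wo(D)$ if and only
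if it vanishes q.e.\ outside the open set $D$, and that
\begin{equation}\label{Eq:ball}
c_p(\bar B_t,B_R)=c_p(\pl B_t,B_R)=\sigma_N\big(\Gm(t)-\Gm(R)\big)^{1-p},
\qquad0<t<R\le2 .
\end{equation}
Let $\kappa=2^{\frac{N-1}{p-1}}$. For $t\le1$ one has
$\Gm(t)\ge\Gm(t)-\Gm(2t)\ge t|\Gm'(t)|/\kappa$, and hence
\begin{equation}\label{Eq:doubling}
\Gm(t)\le(t'/t)^\kappa\,\Gm(t')\qquad\text{for }0<t\le t'\le1.
\end{equation}
We also need the Harnack inequality of \cite{DT}: a non-negative
$K$-minimum $w$ in $B_{2r}(x)$ satisfies
$\sup_{B_r(x)}w\le\gm\inf_{B_r(x)}w$.

\subsection{Obstacles and Truncations}\label{S:obst}
For the $p$-energy, the next two lemmas are essentially contained in
\cite{BM}; for the second, see also \cite[\S2.1]{DG}.

\begin{lemma}\label{Lm:obst}
Let $D$ be open and bounded, and let $f$ satisfy (\ref{Eq:f}) in $D$ and
be convex in $\xi$. Let $v$ be a Q-superminimum for $J$ in $D$, and let
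$g\in W^{1,p}(D)$ satisfy $(g-v)_+\in\wo(D)$. Then there is a Q-minimum
$w$ for $J$ in $D$, which is also a $1$-subminimum for $J$, such that
$w\le v$ and $w-g\in\wo(D)$.
\end{lemma}

\begin{proof}
The class of those $w\le v$ with $w-g\in\wo(D)$ is weakly closed and
contains $\min\{g,v\}$. The functional $J(\cdot\,;D)$ is coercive on it,
and weakly lower semicontinuous (\cite[Chapter~4]{giusti}). Let $w$ be a
minimizer in this class. If $\vp\le0$, then $w+\vp$ is in the class, so
(\ref{Eq:Qmin}) holds with constant $1$. If $\vp\ge0$, put $z=w+\vp$.
Then $\min\{z,v\}$ is in the class, and $0\le(z-v)_+\le\vp$. Therefore
\[
J(w;[\vp>0])\le J(z;[\vp>0]\cap[z\le v])+J(v;[z>v])\le Q\,J(z;[\vp>0]).
\]
For general $\vp$, add the inequalities for $\vp_+$ and $-\vp_-$.
\end{proof}

\begin{lemma}\label{Lm:ext}
Let $u$ be a Q-minimum in $E$ with datum $g$, and let
$k>\max_{\ple\cap\bar B_R}g$. Let $z=(u-k)_+$ in $E$ and $z=0$ outside
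$E$. Then $z$ is a bounded $K$-subminimum in $B_R$, and $z=0$ q.e.\ in
$B_R\setminus E$.
\end{lemma}

\begin{proof}
For $l>\max_{\ple}g$ one has $(u-l)_+\in\wo(E)$, and (\ref{Eq:Qmin}) with
$\vp=-(u-l)_+$ gives $u\le l$. Next, let $\z\ge0$ be a cutoff function,
equal to $1$ on $B_R$, such that $g<k$ at the points of $\ple$ in its
support. Then $0\le\z z\le\z|u-g|+\z(g-k)_+$ in $E$, so that
$\z z\in\wo(E)$. Thus $z\in W^{1,p}(B_R)$, and $z=0$ q.e.\ in
$B_R\setminus E$. If $0\le\vp\in\wo(B_R)$, then
$\tilde\vp=\min\{\vp,z\}\in\wo(E)$, and
\[
\int_{[\vp>0]}|Dz|^pdx=\int_{[\tilde\vp>0]}|Du|^pdx
\le K\int_{[\tilde\vp>0]}|D(u-\tilde\vp)|^pdx .
\]
On $[\tilde\vp>0]$ we have $u-\tilde\vp=k+(z-\vp)_+$, so the last integral
is at most $\int_{[\vp>0]}|D(z-\vp)|^pdx$.
\end{proof}

\subsection{Potentials of Measures}\label{S:pot}
Write $\Delta_pv=\dvg(|Dv|^{p-2}Dv)$. Consider non-negative measures $\nu$
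in the dual of $\wo(B_2)$, supported in $\bar B_{1/8}$, and let $|\nu|$ be
the total mass. Denote by $P\nu\in\wo(B_2)$ the $p$-superharmonic solution
of $-\Delta_p(P\nu)=\nu$. By homogeneity and comparison,
\begin{equation}\label{Eq:Pmono}
\nu'\ge m^{p-1}\nu\quad\Longrightarrow\quad P\nu'\ge m\,P\nu\qquad(m>0).
\end{equation}
Testing the equation with $\min\{P\nu,m\}$ shows, for compact
$F\subset B_2$, that
\begin{equation}\label{Eq:weak}
P\nu\ge m\ \text{ q.e.\ on }F\quad\Longrightarrow\quad
c_p(F,B_2)\le m^{1-p}|\nu|.
\end{equation}
Each compact $F\subset\bar B_{1/8}$ carries a capacitary measure $\mu_F$,
such that $|\mu_F|=c_p(F,B_2)$, $P\mu_F\le1$, and $P\mu_F=1$ q.e.\ on $F$.
Define the Wolff potentials
\[
W\nu(x,r)=\int_0^r\nu\big(B_t(x)\big)^{\frac1{p-1}}|\Gm'(t)|\,dt,
\qquad W\nu(x)=W\nu(x,\tfrac12).
\]

\begin{proposition}\label{Prop:wolff}
There is $\Lm=\Lm(N,p)\ge1$ such that
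\begin{equation}\label{Eq:wolff}
\Lm^{-1}W\nu\le P\nu\le\Lm\,W\nu\qquad\text{in }\bar B_{1/8}.
\end{equation}
\end{proposition}

\begin{proof}
By \cite[Theorem~1.6]{KM}, if $w\ge0$ is $p$-superharmonic in $B_{3r}(x)$
and $-\Delta_pw=\nu$, then, with $C=C(N,p)$,
\[
C^{-1}W\nu(x,r)\le w(x)\le C\inf_{B_r(x)}w+C\,W\nu(x,2r).
\]
Take $w=P\nu$, $r=\frac12$ and $|x|\le\frac18$. By (\ref{Eq:weak}), the
infimum is at most a constant times $|\nu|^{1/(p-1)}$, and so is
$W\nu(x,1)-W\nu(x)$. Since $\nu(B_t(x))=|\nu|$ for $t>\frac14$, the number
$|\nu|^{1/(p-1)}$ is at most a constant times $W\nu(x)$.
\end{proof}

\subsection{A Differential Inequality for Q-Superminima}\label{S:diff}
By a \emph{test function} in an open set $D$ we mean a bounded,
non-negative function in $W^{1,p}(D)$ with compact support in $D$. Set
\[
\lm=(p-1)\Big(1-\frac1\al\Big),\qquad\text{so that}\qquad
1+\lm=p-\frac{p-1}\al=\frac{\al^{p-1}}K .
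\]
Given a locally Lipschitz function $a$ in $D$, let $\mathcal S_a(D)$ be
the class of locally bounded $v\in W^{1,p}_{\rm loc}(D)$, such that $v-a$
is locally bounded below by positive constants, and
\begin{equation}\label{Eq:S}
-\Delta_pv\ge\cB[v]:=\frac{(p-1)|Da|\,|Dv|^{p-1}-\lm|Dv|^p}{v-a}
\end{equation}
weakly, against all test functions. For constant $a$, this says that
$(v-a)^{1/\al}$ is $p$-superharmonic. The term with $Da$ allows the base
level $a$ to move. By a partition of unity, membership in
$\mathcal S_a(D)$ is a local property. The first lemma is the usual
argument for Kato's inequality.

\begin{lemma}\label{Lm:min}
If $v_1,v_2\in\mathcal S_a(D)$, then $\min\{v_1,v_2\}\in\mathcal S_a(D)$.
\end{lemma}

\begin{proof}
Let $\vp$ be a test function, $\mathbf A_i=|Dv_i|^{p-2}Dv_i$, and
$\vartheta=\min\{1,(v_2-v_1)_+/\tau\}$ for $\tau>0$. Test the inequality
for $v_1$ with $\vp\vartheta$, the one for $v_2$ with $\vp(1-\vartheta)$,
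and add. By monotonicity $(\mathbf A_1-\mathbf A_2)\cdot D\vartheta\le0$.
Hence
\[
\int_D\big[\vartheta\mathbf A_1+(1-\vartheta)\mathbf A_2\big]\cdot D\vp\,dx
\ge\int_D\big[\vartheta\,\cB[v_1]+(1-\vartheta)\cB[v_2]\big]\vp\,dx .
\]
As $\tau\to0$, $\vartheta$ tends to the characteristic function of
$[v_1<v_2]$, and dominated convergence applies.
\end{proof}

\begin{proposition}\label{Prop:calib}
Let $v\in\mathcal S_a(D)$. There is a Carath\'eodory integrand $f$, convex
in $\xi$ and satisfying (\ref{Eq:f}) in $D$, such that both $v$ and
$\bar v=\min\{v,1\}$ satisfy (\ref{Eq:Qmin}) for all test functions $\vp$
in $D$.
\end{proposition}

\begin{proof}
Put $Y(x,s)=\max\big\{1,\frac{s-a(x)}{v(x)-a(x)}\big\}$ and
\[
\ell(x,s,\xi)=\frac1{1+\lm}\Big[p\,Y^{p-1}|Dv(x)|^{p-1}|\xi|
-\frac{p-1}\al\,Y^p|Dv(x)|^p\Big].
\]
By Young's inequality the bracket is at most $\al^{p-1}|\xi|^p$, so
$\ell\le K|\xi|^p$. Also $\ell(x,v,Dv)=|Dv|^p$. Therefore
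\[
f(x,s,\xi)=C_o\max\big\{|\xi|^p,\ Q^{-1}\ell(x,s,\xi)\big\}
\]
is a Carath\'eodory function, is convex in $\xi$, satisfies (\ref{Eq:f}),
and $f(x,v,Dv)=C_o|Dv|^p$.

Let $\vp$ be a test function, $z=v+\vp$, and $Y=Y(x,z)=(z-a)/(v-a)$. In
(\ref{Eq:S}) use the test function $\Phi=(v-a)(Y^p-1)$, of the type
occurring in Picone's identity (\cite{AH}). Its gradient vanishes a.e.\ on
$[\vp=0]$, and
\[
D\Phi=pY^{p-1}Dz-\big[(p-1)Y^p+1\big]Dv+\big[(p-1)Y^p+1-pY^{p-1}\big]Da.
\]
Since $Y\ge1$, the last bracket lies between $0$ and $(p-1)(Y^p-1)$. Thus
the contribution of $Da$ to $|Dv|^{p-2}Dv\cdot D\Phi$ is dominated by its
contribution to $\cB[v]\Phi$, and we obtain
\begin{align*}
\int_{[\vp>0]}pY^{p-1}|Dv|^{p-1}|Dz|\,dx
&\ge\int_{[\vp>0]}\big[(p-1)Y^p+1-\lm(Y^p-1)\big]|Dv|^pdx\\
&=\int_{[\vp>0]}\Big[\frac{p-1}\al\,Y^p+1+\lm\Big]|Dv|^pdx .
\end{align*}
This says that
\[
J(v;[\vp>0])=C_o\int_{[\vp>0]}|Dv|^pdx
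\le C_o\int_{[\vp>0]}\ell(x,z,Dz)\,dx\le Q\,J(z;[\vp>0]).
\]
For $\bar v$, put $z=\bar v+\vp$ and $\tilde\vp=(\min\{z,1\}-v)_+$. This
is a test function, with $[\tilde\vp>0]=[\vp>0]\cap[v<1]$. Since $f\ge0$
and $f(x,s,0)=0$,
\[
J(\bar v;[\vp>0])=J(v;[\tilde\vp>0])\le
Q\,J(\min\{z,1\};[\tilde\vp>0])\le Q\,J(z;[\vp>0]).
\]
\end{proof}

\section{Proof of Theorem~\ref{Thm:main}: Sufficiency}\label{S:suff}
\subsection{Estimating the Energy of Sublevel Sets}\label{S:level}
\begin{proposition}\label{Prop:level}
Let $F\subset B_R$ be compact. Let $w\in\wo(B_R)$ be a $K$-superminimum in
$B_R\setminus F$, with $0\le w\le1$ and $w=1$ q.e.\ on $F$. Set
$\cE(t)=\int_{[w<t]}|Dw|^pdx$. Then
\begin{equation}\label{Eq:level}
\cE(1)\le\al^{p-1}s^{\frac{p-1}\al-p}\,\cE(s)\qquad\text{for all }0<s\le1.
\end{equation}
\end{proposition}

\begin{proof}
Since $K$ can be increased, the case $\al=1$ follows from the case $\al>1$
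in the limit. So let $\al>1$, and put $q=p(1-1/\al)$; then
$K\al^{-p}=1/(1+q\al)$. The function $\cE$ is continuous, because $Dw=0$
a.e.\ on each level set of $w$. For $s<t\le1$ define
\[
\Phi(\tau)=\begin{cases}
(t/s)^{1-\frac1\al}\,\tau&\text{for }0\le\tau\le s,\\
t^{1-\frac1\al}\,\tau^{\frac1\al}&\text{for }s\le\tau\le t,\\
\tau&\text{for }\tau\ge t.
\end{cases}
\]
The function $\Phi(w)-w$ is non-negative, belongs to
$\wo(B_R\setminus F)$, and is positive exactly on $[0<w<t]$. Hence
\[
\cE(t)\le K\,t^q\Big[s^{-q}\cE(s)+\al^{-p}\int_s^t\tau^{-q}\,d\cE(\tau)\Big].
\]
Set $e(t)=t^{-q}\cE(t)$. An integration by parts gives
\[
(1+q\al)\,e(t)\le\al^pe(s)+e(t)-e(s)+q\int_s^te(\tau)\frac{d\tau}\tau .
\]
Since $\al^p-1\le p(\al-1)\al^{p-1}=q\al\cdot\al^{p-1}$, we find
\[
e(t)\le\al^{p-1}e(s)+\frac1\al\int_s^te(\tau)\frac{d\tau}\tau .
\]
By Gronwall's lemma, $e(1)\le\al^{p-1}s^{-1/\al}e(s)$. This is
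(\ref{Eq:level}), as $q+\frac1\al=p-\frac{p-1}\al$.
\end{proof}

\subsection{Estimating a $K$-Superminimum from Below by Capacity}
\begin{proposition}\label{Prop:cap}
Let $4r\le R$, and let $F\subset\bar B_r$ be compact. Let $v$ be a
$K$-superminimum in $B_R$, with $0\le v\le1$ and $v=1$ q.e.\ on $F$. Then
\begin{equation}\label{Eq:cap}
\essinf_{B_{2r}}v\ge\frac1\gm
\bigg(\frac{c_p(F,B_R)}{c_p(\bar B_{2r},B_R)}\bigg)^{\frac\al{p-1}} .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{Lm:obst} to the $p$-energy in $D=B_R\setminus F$, taking
as datum a function $\z\in C_o^\infty(B_R)$ with $0\le\z\le1$ and $\z=1$
on $F$. We get $w\in\wo(B_R)$, with $w\le v$ and $w=1$ q.e.\ on $F$, which
is a $K$-minimum and a subsolution of the $p$-Laplace equation in $D$.
Testing with $w_-$ shows that $w\ge0$.

Let $s_o=\max_{\pl B_{2r}}w$, and let $s\in(0,1]$ with $s\ge s_o$. Let $h$
be the capacitary potential of $\bar B_{2r}$ in $B_R$. By comparison,
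$w\le sh$ in $B_R\setminus B_{2r}$. Hence, at the points of $[w<s]$,
either $w<sh$ or $w=sh$. Testing with $(sh-w)_+\in\wo(D)$ gives
\[
\cE(s)\le\int_{[w<sh]}|Dw|^pdx+\int_{[w=sh]}|D(sh)|^pdx
\le Ks^p\,c_p(\bar B_{2r},B_R).
\]
Since $c_p(F,B_R)\le\cE(1)$, Proposition~\ref{Prop:level} yields
\[
c_p(F,B_R)\le K\al^{p-1}s^{\frac{p-1}\al}\,c_p(\bar B_{2r},B_R),
\]
and the same then holds with $s_o$ in place of $s$. By the Harnack
inequality along a chain of balls centered on the connected set
$\pl B_{2r}$, we have $m=\min_{\pl B_{2r}}w\ge s_o/\gm$. Finally, the
function equal to $(m-w)_+$ in $B_{2r}$ and to zero elsewhere is in
$\wo(D)$. Testing with it shows that it vanishes. Thus
$v\ge w\ge s_o/\gm$ in $B_{2r}$.
\end{proof}

\subsection{The Iteration}
Let $k$ and $z$ be as in Lemma~\ref{Lm:ext}. Put $A=2^\kappa$, and define
$r_j$ and $m_j$, for $j\ge0$, by
\[
\Gm(r_j)=A^{2j}\Gm(R),\qquad m_j=\essup_{B_{r_j}}z .
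\]
By (\ref{Eq:doubling}), $4r_{j+1}\le r_j$ and
$\Gm(2r_{j+1})-\Gm(r_j)\ge(A^{-1}-A^{-2})\Gm(r_{j+1})$. If $m_j>0$, apply
Proposition~\ref{Prop:cap} in $B_{r_j}$ to $v=1-z/m_j$ and
$F=E^c\cap\bar B_{r_{j+1}}$. Using (\ref{Eq:ball}) and
$c_p(F,B_{r_j})\ge c_p(F,B_2)$, we get
\[
m_{j+1}\le\Big(1-\frac1\gm\,\theta^\al(r_{j+1})\Big)m_j .
\]
This also holds if $m_j=0$. For $r_{j+1}\le t\le r_j$ one has
$\theta(t)\le A^2\theta(r_j)$, and the integral of $|\Gm'|/\Gm$ over this
interval is $2\ln A$. Since $\theta\le1$, it follows that for
$r_{n+1}<\rho\le r_n$
\[
I_\al(0;\rho,R)\le\gm+\gm\sum_{j=1}^n\theta^\al(r_j).
\]
Therefore
\[
\sup_{E\cap B_\rho}(u-k)_+\le m_n\le
\gm\exp\Big(-\frac1\gm I_\al(0;\rho,R)\Big)\sup_{E\cap B_R}(u-k)_+ .
\]
Let $k$ decrease to $g(0)+\max_{\ple\cap\bar B_R}|g-g(0)|$, and argue in
the same way for $-u$. This proves (\ref{Eq:est}). If
$I_\al(0;0,1)=\infty$, then letting first $\rho\to0$ and then $R\to0$
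shows that the origin is regular.

\section{Proof of Theorem~\ref{Thm:main}: Necessity}\label{S:nec}
Assume that $I_\al(0;0,1)<\infty$. Replacing the radius $2$ in
(\ref{Eq:theta}) by a larger one changes $\Gm$ and $\theta$ on $(0,1]$ by
factors bounded above and below. Hence the convergence of the Wiener
integral is invariant under dilations, and we may assume $E\subset B_1$.
From now on $\Gm$ also denotes the function $x\mapsto\Gm(|x|)$, which is
$p$-harmonic in $B_2\setminus\{0\}$.

We construct $v\in\mathcal S_a(B_2\setminus\{0\})$ such that $v\ge1$ q.e.\
on $E^c$ near the origin, while $v\le\frac12$ on sets of positive measure
accumulating at the origin. With $\Lm$ as in (\ref{Eq:wolff}), fix
\[
C_*=4\cdot3^{\frac1{p-1}}\Lm^2,\qquad M=3C_*,\qquad L=2M^2,
\]
\[
b=2e^{C_*}+1,\qquad c_o=(p-1)2^{-p}L^{-\frac{p-1}2}.
\]
If $\al=1$, put $T=1$. If $\al>1$, choose $T$ so large that
\begin{equation}\label{Eq:T}
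T\ge4b\qquad\text{and}\qquad\lm^{p-1}c_oT\ge4b^p(p-1)^p .
\end{equation}

\subsection{Potentials at Each Scale}\label{S:scale}
Define now $r_j$ by $\Gm(r_j)=L^j$, and fix $j_o\ge1$ with
$r_{j_o}<\frac18$. Consider the shells
\[
\Sigma_j=\big[L^j\le\Gm\le L^{j+1}\big],\quad
U_j=\big[\tfrac12L^j<\Gm<2L^j\big],\quad
V_j=\big[\tfrac14L^j\le\Gm\le4L^j\big].
\]
The $V_j$ are pairwise disjoint, since $L>16$. For $r_j\le t\le r_{j-1}$
one has $\theta(t)\ge\theta(r_j)/L$, so that
$\sum_j\theta^\al(r_j)<\infty$. For $\eps\in(0,1)$, to be chosen, define
$d_j>0$ by
\[
d_j^\al=\sum_{i\ge j_o}\Big(1+\frac1T\Big)^{-|i-j|}
\Big[\Big(\frac{\theta(r_i)}\eps\Big)^\al+2^{-i}\Big],\qquad j\ge j_o .
\]
Then
\begin{equation}\label{Eq:d}
\theta(r_j)\le\eps d_j,\qquad\sum_jd_j^\al<\infty,\qquad
|d_{j+1}^\al-d_j^\al|\le\frac1T\min\{d_j^\al,d_{j+1}^\al\}.
\end{equation}
Let $F_j=\Sigma_j\setminus E$ and $\mu_j=d_j^{1-p}\mu_{F_j}$. Since
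$F_j\subset E^c\cap\bar B_{r_j}$,
\begin{equation}\label{Eq:mu}
|\mu_j|\le\sigma_N(\eps L^{-j})^{p-1},\qquad
P\mu_j=1/d_j\ \text{ q.e.\ on }F_j .
\end{equation}
For $j>j_o$, let $\mu_j^*$ be the restriction of $\mu_{j-1}+\mu_j$ to
$V_j$, and let $h_j=P\mu_j^*$. Also set
\[
G_j=\min\big\{L^{\frac12-j}\Gm,\ (L^{-j}\Gm)^{\frac12},\ L^{\frac12}\big\}.
\]
This is a concave, non-decreasing function of $\Gm$. Thus $G_j=P\beta_j$
for a non-negative measure $\beta_j$ supported in
$\Sigma_{j-1}\cup\Sigma_j$. In $[L^{j-1}<\Gm<L^{j+1}]$ we have
$G_j=(L^{-j}\Gm)^{1/2}$, and there
\begin{equation}\label{Eq:beta}
\beta_j=(p-1)2^{-p}G_j^{p-1}|D\ln\Gm|^p\ge c_o|D\ln\Gm|^p .
\end{equation}
For $j\ge j_o+2$ define
\[
\nu_j=\beta_j+\mu_{j-1}+\mu_j+M^{p-1}\big(\mu^*_{j-1}+\mu^*_{j+1}\big),
\qquad w_j=P\nu_j .
\]
The measure $\nu_j$ is dominated by a finite sum of measures with bounded
potentials. Hence $w_j$ is bounded in $\bar B_{1/8}$ by (\ref{Eq:wolff}),
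and in $B_2$ by the maximum principle.

\begin{lemma}\label{Lm:w}
If $\eps=\eps(N,p)$ is small enough, then for all $j\ge j_o+3$, on $U_j$,
\begin{equation}\label{Eq:w}
w_j\le C_*\max\{1,h_j\},\qquad w_{j+1}\ge Mh_j,\qquad
w_{j-1}\ge M\max\{1,h_j\}.
\end{equation}
Moreover, $U_j\cap[h_j\le1]$ has positive measure.
\end{lemma}

\begin{proof}
By (\ref{Eq:Pmono}), $w_{j\pm1}\ge Mh_j$, and
$w_{j-1}\ge G_{j-1}\ge(L/2)^{1/2}=M$ on $U_j$.

For the upper bound write $\nu_j=\beta_j+\mu_j^*+\nu_j'$. Then
$\nu_j'(V_j)=0$, and by (\ref{Eq:mu})
$|\nu_j'|^{1/(p-1)}\le C\eps L^{-j}$, with $C=C(N,p)$. By
(\ref{Eq:doubling}), there is $c=c(N,p)\in(0,1)$ such that
$B_{c|x|}(x)\subset V_j$ for all $x\in U_j$. For such $x$, and $\eps$
small,
\[
W\nu_j'(x)\le|\nu_j'|^{\frac1{p-1}}\,\Gm(c|x|)\le2Cc^{-\kappa}\eps\le1 .
\]
Using (\ref{Eq:wolff}) in both directions, and $G_j\le\sqrt2$ on $U_j$,
\[
w_j\le3^{\frac1{p-1}}\Lm\big(W\beta_j+W\mu_j^*+W\nu_j'\big)
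\le3^{\frac1{p-1}}\Lm^2(G_j+h_j+1)\le C_*\max\{1,h_j\}.
\]
Finally, if $h_j>1$ a.e.\ in the open set $U_j$, then $h_j\ge1$ q.e.\ on
$\pl B_{r_j}$. By (\ref{Eq:ball}), (\ref{Eq:weak}) and (\ref{Eq:mu}),
\[
\sigma_NL^{-j(p-1)}\le|\mu_j^*|\le
\sigma_N\eps^{p-1}(1+L^{p-1})L^{-j(p-1)},
\]
which is false for small $\eps$.
\end{proof}

\subsection{Raising the Potentials to the Power $\al$}\label{S:power}
Fix $\eps$ as in Lemma~\ref{Lm:w}. For $Z\ge1$ define $H(Z)$ by
\[
H(1)=1,\qquad\frac{ZH'(Z)}{H(Z)}=\Big(1-\frac1\al\Big)
\big(1-Z^{-\frac1{p-1}}\big).
\]
Then $H$ is non-decreasing, and $e^{1-p}Z^{1-1/\al}\le H(Z)\le Z$. Let
$\psi$ be the solution on $[0,\infty)$ of
\[
\psi'=H(1+\psi/T),\qquad\psi(0)=0 .
\]
It is smooth and convex, with $\psi'\ge1$. From $\psi'\le1+\psi$ and
$\psi'\ge e^{1-p}(\psi/T)^{1-1/\al}$ we get
\begin{equation}\label{Eq:psi}
\psi(C_*)\le e^{C_*},\qquad\psi(s)\ge c_1s^\al\quad\text{with}\quad
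c_1=(e^{1-p}/\al)^\al\,T^{1-\al}.
\end{equation}
Moreover, with $Z=1+\psi/T$,
\begin{equation}\label{Eq:psi2}
(p-1)\frac{\psi''}{(\psi')^2}=\frac{\lm\big(1-Z^{-\frac1{p-1}}\big)}{TZ}.
\end{equation}
Put $\eta_j=2d_j^\al/c_1$. By (\ref{Eq:d}),
$\frac12\le\eta_{j+1}/\eta_j\le2$, and we can fix $n\ge j_o+3$ such that
$\psi(C_*)\sum_{j\ge n}\eta_j\le\frac12$. For $j\ge n$ set
\[
a_j=\psi(C_*)\sum_{n\le i<j}\eta_i,\qquad v_j=a_j+\eta_j\psi(w_j).
\]
Let $\Omega_n=[0<\Gm<L^{n+1}]$, and $\Omega_j=[L^{j-1}<\Gm<L^{j+1}]$ for
$j>n$.

\begin{lemma}\label{Lm:vj}
There is a locally Lipschitz function $a$ in $B_2\setminus\{0\}$ such that
$v_j\in\mathcal S_a(\Omega_j)$ for all $j\ge n$.
\end{lemma}

\begin{proof}
If $\al=1$, then $\psi(s)=s$, each $v_j$ is a non-negative supersolution,
and we take $a\equiv-1$.

Let $\al>1$, and put $\bar a_j=a_j-\frac12T\eta_j$. Let $a=\bar a_n$ on
$[\Gm\le L^n]$. On $\Sigma_j$, for $j\ge n$, let $a$ be the affine
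function of $\ln\Gm$ which equals $\bar a_j$ on $\pl B_{r_j}$ and
$\bar a_{j+1}$ on $\pl B_{r_{j+1}}$. By (\ref{Eq:d}) and (\ref{Eq:psi}),
$|\bar a_{j+1}-\bar a_j|\le b\min\{\eta_j,\eta_{j+1}\}$. Since
$\ln L\ge1$, it follows that
\[
|a-\bar a_j|\le b\eta_j,\qquad|Da|\le b\eta_j|D\ln\Gm|
\qquad\text{in }\Omega_j .
\]
Put $Z=1+\psi(w_j)/T$. As $T\ge4b$, the first inequality gives
\begin{equation}\label{Eq:base}
\tfrac14\eta_jTZ\le v_j-a\le\eta_jTZ\qquad\text{in }\Omega_j .
\end{equation}
The second, together with (\ref{Eq:beta}), gives
$\nu_j\ge c_o(b\eta_j)^{-p}|Da|^p$ in $\Omega_j$; for $j=n$, note that
$Da=0$ in $[\Gm<L^n]$.

Test $-\Delta_pw_j=\nu_j$ with $(\eta_j\psi'(w_j))^{p-1}\vp$, where $\vp$
is a test function in $\Omega_j$. Using $\psi'\ge1$ and (\ref{Eq:psi2}),
and then (\ref{Eq:base}), we obtain, in the weak sense,
\begin{align*}
-\Delta_pv_j&\ge-\frac{\lm\big(1-Z^{-\frac1{p-1}}\big)}{\eta_jTZ}|Dv_j|^p
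+\frac{c_o}{b^p\eta_j}|Da|^p\\
&\ge\frac1{v_j-a}\Big[-\lm|Dv_j|^p+\lm Z^{-\frac1{p-1}}|Dv_j|^p
+\frac{c_oT}{4b^p}\,Z\,|Da|^p\Big].
\end{align*}
For $X_1,X_2\ge0$ one has $X_1+X_2\ge X_1^{(p-1)/p}X_2^{1/p}$. Apply this
to the last two terms in the bracket. The powers of $Z$ cancel, and by
(\ref{Eq:T}) their sum is at least
\[
\Big(\frac{\lm^{p-1}c_oT}{4b^p}\Big)^{\frac1p}|Dv_j|^{p-1}|Da|
\ge(p-1)|Dv_j|^{p-1}|Da| .
\]
This is (\ref{Eq:S}).
\end{proof}

\subsection{Joining the Scales}\label{S:join}
On $U_j$ put $m=\max\{1,h_j\}$. Since $\psi$ is convex and $\psi(0)=0$, we
have $\psi(3s)\ge3\psi(s)$. From (\ref{Eq:w}) and $M=3C_*$ we get, on
$U_j$,
\begin{align}
v_j&\le a_j+\eta_j\psi(C_*m),\label{Eq:upper}\\
v_{j+1}&\ge a_j+\eta_j\psi(C_*)+\tfrac12\eta_j\psi(3C_*h_j)
\ge a_j+\eta_j\psi(C_*m),\notag\\
v_{j-1}&\ge a_j-\eta_{j-1}\psi(C_*)+\eta_{j-1}\psi(3C_*m)
\ge a_j+\eta_j\psi(C_*m).\notag
\end{align}
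The first two lines hold for $j\ge n$, and the third for $j>n$. Define
\[
v=v_n\ \text{ in }[0<\Gm\le L^n],\qquad
v=\min\{v_j,v_{j+1}\}\ \text{ in }\Sigma_j,\quad j\ge n .
\]
By these inequalities the definition is consistent, and $v=v_j$ in $U_j$.
The sets $[0<\Gm<L^n]$, the $U_j$, and the interiors of the $\Sigma_j$,
for $j\ge n$, form an open cover of $B_2\setminus\{0\}$. Therefore, by
Lemmas~\ref{Lm:vj} and \ref{Lm:min},
\[
0\le v\in\mathcal S_a(B_2\setminus\{0\}).
\]
For $i\ge n$ and $j\in\{i,i+1\}$ we have $\nu_j\ge\mu_i$. By (\ref{Eq:mu})
and (\ref{Eq:psi}), $v_j\ge\frac12\eta_ic_1d_i^{-\al}=1$ q.e.\ on $F_i$.
Hence
\begin{equation}\label{Eq:one}
v\ge1\quad\text{q.e.\ in }\bar B_{r_n}\setminus E .
\end{equation}
On the other hand, (\ref{Eq:upper}) gives
\begin{equation}\label{Eq:half}
v\le a_{j+1}\le\tfrac12\quad\text{in }U_j\cap[h_j\le1],\qquad j\ge n.
\end{equation}
These sets have positive measure. By (\ref{Eq:one}), for $j>n$ they are
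contained in $E$, up to null sets.

\subsection{A Q-Minimum That Does Not Attain Its Datum}
Let $f$ be the integrand given by Proposition~\ref{Prop:calib} for $v$,
and let $\bar v=\min\{v,1\}$. For $\z\in C_o^\infty(B_2\setminus\{0\})$
with $0\le\z\le1$, take $\vp=(2\z-\bar v)_+$ in (\ref{Eq:Qmin}). This
gives
\[
\int_{[\z=1]}|D\bar v|^pdx\le2^pK\int_{B_2}|D\z|^pdx .
\]
Since $p\le N$, we can have $\z=1$ on $B_1\setminus B_\rho$ with the
right-hand side bounded as $\rho\to0$. Thus $\bar v\in W^{1,p}(B_1)$.

Given $0\le\vp\in\wo(E)$, choose $0\le\vp_k\in C_o^\infty(E)$ converging
to $\vp$ in $W^{1,p}(E)$ and a.e. The test functions $\min\{\vp,\vp_k\}$
converge to $\vp$ in $W^{1,p}(E)$, and the characteristic functions of
their positivity sets converge a.e.\ to that of $[\vp>0]$. By
(\ref{Eq:f}) we can pass to the limit in (\ref{Eq:Qmin}). Hence $\bar v$
is a Q-superminimum for $J$ in $E$.

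Let $g$ be Lipschitz and supported in $B_{r_n}$, with $0\le g\le1$ and
$g(0)=1$. By (\ref{Eq:one}), $(g-\bar v)_+\in\wo(E)$. Lemma~\ref{Lm:obst}
provides a Q-minimum $u$ for $J$ in $E$, with datum $g$, such that
$u\le\bar v$. By (\ref{Eq:half}),
\[
\liminf_{E\ni x\to0}u(x)\le\tfrac12<g(0).
\]
This completes the proof of Theorem~\ref{Thm:main}.
\hfill\rule{.6em}{.6em}

\section{Proofs of the Corollaries}\label{S:cor}
We write $X\approx X'$ if the ratio $X/X'$ stays between two positive
constants.

\subsection{Proof of Corollary~\ref{Cor:K}}
Let $\al$ correspond to $K$. Define $r_j$ and $\rho_j$ by $\Gm(r_j)=2^j$
and $\Gm(\rho_j)=j^{1/\al}2^j$, and choose points $x_j$ with $|x_j|=r_j$.
By (\ref{Eq:doubling}), $r_{j+1}\le2^{-1/\kappa}r_j$ for large $j$, and
$\rho_j/r_j\to0$. Hence, for a large $j_1$, the balls
$\bar B_{\rho_j}(x_j)$ with $j\ge j_1$ are pairwise disjoint and contained
in $B_{1/2}$. Let $E$ be obtained from $B_1$ by removing these balls and
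the origin. The $j$-th ball has capacity $\approx\Gm(\rho_j)^{1-p}$ in
$B_2$. By monotonicity and subadditivity of the capacity,
\[
\theta(t)\approx j^{-1/\al}\qquad\text{for }r_{j+1}\le t\le r_j,\quad
j\ge j_1 .
\]
Thus $I_{\al'}(0;0,1)$ diverges if and only if $\sum_j j^{-\al'/\al}$
does, that is, if and only if $\al'\le\al$.

For the cusp in $\rr^3$ and small $t$, the set $E^c\cap\bar B_t$ lies in a
circular cylinder of length $t$ and radius $t^2$, and contains one of
length $t/4$ and radius $t^2/16$. The Newtonian capacity of a cylinder of
length $l$ and radius $r\le l/2$ is well known to be
$\approx l/\ln(l/r)$. Hence $\dl_0(t)\approx1/\ln(1/t)$, and
$I_{\al'}(0;0,1)$ diverges for $\al'=1$ and converges for all $\al'>1$.
\hfill\rule{.6em}{.6em}

\subsection{Proof of Corollary~\ref{Cor:Kellogg}}
For small $t$ the function $h(t)=[\Gm(t)\ln^2\Gm(t)]^{1-p}$ is increasing,
and $h(t/2)/h(t)\to2^{p-N}$ as $t\to0$. Fix a small $l_0$, and define
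$l_k$ by $h(l_k)=2^{-kN}h(l_0)$; then $l_{k+1}<l_k/2$. Let
$F\subset B_{1/16}$ be the Cantor set whose $k$-th generation consists of
$2^{kN}$ corner cubes of side $l_k$. Let $\mu$ be the measure on $F$ that
gives each of them mass $2^{-kN}$. Then $\mu(B_t(x))\approx h(t)$ for
$x\in F$ and $t\le l_0$, and therefore
\begin{equation}\label{Eq:cantor}
W\mu(x,t)\approx\int_0^t\frac{|\Gm'(s)|\,ds}{\Gm(s)\ln^2\Gm(s)}
=\frac1{\ln\Gm(t)} .
\end{equation}
In particular $\int W\mu\,d\mu<\infty$. By Wolff's inequality
(\cite{HW}), this implies that $\mu$ is in the dual of $W^{1,p}(\rn)$.
Consequently $F$ has positive $p$-capacity.

Let $E=B_1\setminus F$ and $y\in F$. After a translation, $y=0$ and
$F\subset B_{1/8}$. For $t\le l_0/2$, let $\mu'$ be the restriction of
$\mu$ to $B_{2t}$. By (\ref{Eq:cantor}) and (\ref{Eq:wolff}),
$P\mu'\ge c/\ln\Gm(t)$ on $F\cap\bar B_t$, with $c>0$ independent of $t$.
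By (\ref{Eq:weak}),
\[
c_p(F\cap\bar B_t,B_2)\le C\,h(2t)\,[\ln\Gm(t)]^{p-1},
\qquad\text{and so}\qquad\theta_y(t)\le\frac{C'}{\ln\Gm(t)} .
\]
The substitution $\tau=\ln\Gm(t)$ shows that $I_\al(y;0,1)<\infty$ for
every $\al>1$, and Theorem~\ref{Thm:main} applies.
\hfill\rule{.6em}{.6em}

\begin{thebibliography}{99}
\bibitem{AH} W. Allegretto and Y.X. Huang, A Picone's identity for the
$p$-Laplacian and applications, {\it Nonlinear Anal.}, {\bf 32}, (1998),
819--830.
\bibitem{AB} A. Bj\"orn, A weak Kellogg property for quasiminimizers,
{\it Comment. Math. Helv.}, {\bf 81}, (2006), 809--825.
\bibitem{BB} A. Bj\"orn and J. Bj\"orn, Power-type quasiminimizers,
{\it Ann. Acad. Sci. Fenn. Math.}, {\bf 36}, (2011), 301--319.
\bibitem{BBK} A. Bj\"orn, J. Bj\"orn and R. Korte, Minima of
quasisuperminimizers, {\it Nonlinear Anal.}, {\bf 155}, (2017), 264--284.
\bibitem{BM} A. Bj\"orn and O. Martio, Pasting lemmas and
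characterizations of boundary regularity for quasiminimizers,
{\it Results Math.}, {\bf 55}, (2009), 265--279.
\bibitem{JB09} J. Bj\"orn, Necessity of a Wiener type condition for
boundary regularity of quasiminimizers and nonlinear elliptic equations,
{\it Calc. Var. Partial Differential Equations}, {\bf 35}, (2009),
481--496.
\bibitem{JB16} J. Bj\"orn, Sharp exponents and a Wiener type condition for
boundary regularity of quasiminimizers, {\it Adv. Math.}, {\bf 301},
(2016), 804--819; arXiv:1504.08197.
\bibitem{DG} E. DiBenedetto and U. Gianazza, A Wiener-type condition for
boundary continuity of quasi-minima of variational integrals,
{\it Manuscripta Math.}, {\bf 149}, (2016), 339--346; arXiv:1504.01600.
\bibitem{DT} E. DiBenedetto and N.S. Trudinger, Harnack inequalities for
quasi-minima of variational integrals, {\it Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire}, {\bf 1}, (1984), 295--308.
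\bibitem{GZ} R. Gariepy and W.P. Ziemer, A regularity condition at the
boundary for solutions of quasilinear elliptic equations, {\it Arch.
Rational Mech. Anal.}, {\bf 67}, (1977), 25--39.
\bibitem{GG} M. Giaquinta and E. Giusti, Quasi-minima, {\it Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire}, {\bf 1}, (1984), 79--107.
\bibitem{giusti} E. Giusti, {\it Direct Methods in the Calculus of
Variations}, World Scientific, 2003.
\bibitem{HW} L.I. Hedberg and T.H. Wolff, Thin sets in nonlinear potential
theory, {\it Ann. Inst. Fourier}, {\bf 33}, (1983), 161--187.
\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, {\it Nonlinear
Potential Theory of Degenerate Elliptic Equations}, 2nd ed., Dover, 2006.
\bibitem{KM} T. Kilpel\"ainen and J. Mal\'y, The Wiener test and potential
estimates for quasilinear elliptic equations, {\it Acta Math.},
{\bf 172}, (1994), 137--161.
\bibitem{martio} O. Martio, Capacity and potential estimates for
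quasiminimizers, {\it Complex Anal. Oper. Theory}, {\bf 5}, (2011),
683--699.
\bibitem{maz} V.G. Maz'ya, On the continuity at a boundary point of
solutions of quasi-linear elliptic equations, {\it Vestnik Leningrad.
Univ.}, {\bf 25}, (1970), 42--55.
\bibitem{wiener} N. Wiener, The Dirichlet problem, {\it J. Math. Phys.},
{\bf 3}, (1924), 127--146.
\bibitem{ziem} W.P. Ziemer, Boundary regularity for quasiminima,
{\it Arch. Rational Mech. Anal.}, {\bf 92}, (1986), 371--382.
\end{thebibliography}
\end{document}
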